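\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sc}{\mathrm R}
\newcommand{\Rc}{\mathrm{Rc}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\ep}{\varepsilon}
\newcommand{\be}{\bar\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theo]{Remark}

\begin{document}
\title[A priori integral curvature estimates]{Sharp a priori integral curvature estimates for the Ricci flow in four dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

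\begin{abstract}
Let $(M^4,g(t))$, $0\le t<T<\infty$, be any Ricci flow on a closed four manifold. We show that, after a set of times of measure $\eta$ has been removed, the space time integral of $|\Rm|^2$ is at most $C\log(1/\eta)$. No bound on the scalar curvature is assumed. The rate is optimal, and we identify its leading coefficient. In particular, the spatial $L^2$ norm of the curvature is bounded in $L^q(0,T)$ for every $q<2$. These estimates remove the scalar curvature term from the integral estimates of M.~Simon.
\end{abstract}
\maketitle

\section{Introduction}

Let $(M^4,g(t))_{t\in[0,T)}$, $T<\infty$, be a smooth solution of $\partial_tg=-2\Rc$ on a closed, connected four manifold. After scaling we have $\Sc>-1$ at time zero, and hence at all times. Put
\[
f:=\frac{|\Rc|^2}{\Sc+2},\qquad \cE(t):=\int_M\big(|\Rm|^2+f^2\big)\,d\mu_t .
\]
In \cite[Theorem 1.1]{Si}, Simon bounded $\int_Mf\,d\mu_S$ and $\int_0^S\cE\,dt$ in terms of the initial data and of $\int_0^S\int_M\Sc^2$. The last integral may diverge as $S\nearrow T$. We prove estimates in which it does not appear.

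\begin{theo}\label{main}
Let $(M^4,g(t))_{t\in[0,T)}$ be as above. There is a constant $C$, depending only on upper bounds for $T$ and for the volume, curvature and inverse injectivity radius of $g(0)$, such that
\begin{equation}\label{m1}
\sup_{t\in[0,T)}\int_M\frac{|\Rc|^2}{\Sc+2}\,d\mu_t\le C
\end{equation}
and
\begin{equation}\label{m2}
\int_0^T\min\{\cE(t),\Lambda\}\,dt\le C\log\Lambda\qquad\text{for all }\Lambda\ge2 .
\end{equation}
Moreover, for each $\eta\in(0,\frac12]$ there is a set $E\subset[0,T)$ of measure at most $\eta$ with
\begin{equation}\label{m3}
\int_{[0,T)\setminus E}\int_M\Big(|\Rm|^2+\frac{|\Rc|^4}{(\Sc+2)^2}\Big)d\mu_t\,dt\le C\log\frac1\eta .
\end{equation}
\end{theo}

Since $|\Rc|\le2f+1$ and $|\Rc|\le C|\Rm|$, this covers all four estimates of \cite[Theorem 1.1]{Si}. The logarithm cannot be improved: on the product of a round $S^2$ with a flat torus of area $A$ we have $\int_M|\Rm|^2d\mu_t=8\pi A/(T-t)$.

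For a given solution, the coefficient of the logarithm is determined by singularities of this kind. Let $\Sigma$ be the set of those $x\in M$ for which every sequence $(M,(T-t_i)^{-1}g(t_i),x)$, $t_i\nearrow T$, subconverges smoothly to a quotient of $S^2(\sqrt2)\times\R^2$.

\begin{theo}\label{coeff}
For a solution as above, the limit $J_T:=\lim_{t\nearrow T}\Sc\,d\mu_t/d\mu_0$ exists almost everywhere on $\Sigma$, and
\[
\lim_{\Lambda\to\infty}\frac1{\log\Lambda}\int_0^T\min\Big\{\int_M|\Rm|^2d\mu_t,\ \Lambda\Big\}dt=\int_\Sigma J_T\,d\mu_0 .
\]
\end{theo}

\begin{coro}\label{cor}
In the setting of Theorem \ref{main} the following hold, where $C$ may also depend on $q$, $k$ or $p$.
\begin{itemize}
\item[(a)] $\int_0^T\cE^q\,dt\le C$ for $0<q<1$. This fails in general for $q=1$.
\item[(b)] For each $k\ge1$ there is a set $E$ such that, for all $S<T$,
\[
|E\cap(S,T)|\le C(T-S)^k\quad\text{and}\quad\int_{[0,S]\setminus E}\cE\,dt\le C\log\Big(2+\frac1{T-S}\Big).
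\]
\item[(c)] For $1<p\le\infty$ and all $S<T$,
\[
\int_0^S\cE\,dt\le C\log\Big(2+\Big\|\int_M\Sc^2d\mu_t\Big\|_{L^p(0,S)}\Big).
\]
\end{itemize}
\end{coro}

\begin{remark}
One would like to take $E=(T-\eta,T)$ in \eqref{m3}. We do not know whether this is possible in general; \eqref{m2} is that statement for the increasing rearrangement of $\cE$. By (c) it is possible, with $C$ depending on the solution, whenever $\int_M\Sc^2d\mu_t$ grows at most like a power of $1/(T-t)$. Note also that the constants in \cite{Si} are explicit and do not involve noncollapsing. Ours are not explicit and do involve it.
\end{remark}

The main new step is Theorem \ref{tube}. It says that the times at which a point has stayed close to $S^2\times\R^2$ through many scales form a set of polynomially small measure. In Section \ref{away} we show that the rest of space time carries a bounded amount of $|\Rm|^2$. The two results are combined in Section \ref{ineq}.

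\section{Background, previous results and notation}

For bounded scalar curvature, $\int_M|\Rm|^2$ was bounded by Simon \cite{Si} and by Bamler and Zhang \cite{BZ}. Liu and Simon \cite{LS} only require a bound on $\int_M|\Sc|^p$ for some $p>2$, and Huang and Zhang \cite{HZ} treat bounded scalar curvature up to dimension seven. According to the preprint \cite{OA}, closed four dimensional solutions with bounded scalar curvature extend smoothly.

Without curvature assumptions, Bamler's theory \cite{Ba1,Ba2} bounds $|\Rm|$ in $L^q$ of space time for $q<2$; see also \cite{FL1}. The closest results to ours are those of Fang and Li \cite[Theorems 1.6 and 1.7]{FL2}. In dimension four they give a weak $L^2$ bound in space time and a bound for $\int_M|\Rm|\,d\mu_t$. Li \cite{Li} extended the latter to all dimensions. So the bound for $\int_M|\Rc|$ which follows from \eqref{m1} is known, and the main content of Theorem \ref{main} is \eqref{m2}. A weak $L^2$ bound in space time does not control the $L^2$ norm at any time.

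The covering argument in Section \ref{away} is modelled on the neck decompositions of Jiang and Naber \cite{JN} and of Fang and Li \cite{FL2}. In particular, packing flat necks by means of the time function is taken from \cite{FL2}. The separation of growing, neutral and decaying modes near a cylinder is a familiar idea; see \cite{SWX} for mean curvature flow and \cite{BL} for Ricci flow. Our count in Section \ref{cyl} imitates Yomdin's quantitative Sard theorem \cite{Yo}. For earlier bounds on sets of singular times see \cite{CM,KL}.

\medskip
\noindent{\bf Notation.} The letters $c,C$ denote positive constants depending only on the data in Theorem \ref{main}. We write $d_t$, $B_t$, $d\mu_t$ for the distance, balls and measure of $g(t)$, and $t(z)$ for the time of a point $z$ of space time. We put $\square=\nabla_t-\Delta$, where $\nabla_t$ is the time derivative in evolving orthonormal frames. Sectional curvatures are $\Rm_{abab}$. A statement about a time interval refers to the part of it on which the solution exists.

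Fix $t_*>0$, depending only on the data, with $|\Rm|\le C$ for $t\le2t_*$. We shall use the following known facts.

\smallskip
(B1) Let $d\nu_z=(4\pi\tau)^{-2}e^{-\varphi_z}d\mu_{t(z)-\tau}$ be the conjugate heat kernel measure based at $z$. The pointed $\cW$-entropy and Nash entropy are nonincreasing in $\tau$, satisfy $-C\le\cW_z(\tau)\le\cN_z(\tau)\le0$, and
\begin{equation}\label{W}
-\frac d{d\tau}\cW_z(\tau)=2\tau\int_M\Big|\Rc+\nabla^2\varphi_z-\frac g{2\tau}\Big|^2d\nu_z .
\end{equation}
There is $\ep_0>0$ such that $\cN_z(r^2)\ge-\ep_0$ implies $|\Rm|(z)\le Cr^{-2}$. See \cite{Pe,Ba1}.

(B2) If $t\ge t_*$, $r\le c$ and $|\Rm|\le r^{-2}$ on $B_t(x,r)$, then this ball has volume at least $cr^4$, and $|\Rm|\le Cr^{-2}$ on $B_t(x,r/2)\times[t-cr^2,t+cr^2]$. This is noncollapsing together with forward and backward pseudolocality \cite{Pe,Ba2}.

(B3) The space time distance
\[
d^*(z,z')=\inf_{t_*/2\le s\le\min(t(z),t(z'))}\max\Big\{\sqrt{\max(t(z),t(z'))-s},\ d^s_{W_1}(\nu_z,\nu_{z'})\Big\}
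\]
is a metric, and $|t(z)-t(z')|\le d^*(z,z')^2$. For $t(z)\ge t_*$ and $r\le c$, the ball $B^*(z,r)$ has space time volume between $cr^6$ and $Cr^6$ \cite[Section 3]{FL1}. In particular $d^*$ is doubling at these scales.

(B4) Take a sequence of solutions with the same bounds, base points at times $\ge t_*$, and scales tending to zero. After parabolic rescaling, a subsequence converges in the pointed Gromov--Hausdorff sense, with respect to $d^*$, to a space $Z$. Time functions and Nash entropies converge. On the regular part of $Z$, the metrics and conjugate heat kernels converge smoothly \cite[Theorems 1.3, 1.5 and Section 7]{FL1}.

Suppose that the set $\cS=\{p\in Z:\cN_p\equiv\bar\cN\}$ is nonempty for some constant $\bar\cN<0$. Then one of the following holds.
\begin{itemize}
\item[(i)] $\cS$ is a point, or a Euclidean line in one time slice.
\item[(ii)] Up to a time shift, $Z$ is the shrinking $S^2\times\R^2$ or $\R P^2\times\R^2$, $t<0$, completed by the plane $\cS$ at time $0$. Here $\bar\cN=\log2-1$ or $\bar\cN=-1$.
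\item[(iii)] For each $p\in\cS$, the part of $Z$ before time $t(p)$ is a static flat cone $\R^4/\Gamma$, where $\Gamma\ne\{1\}$ acts freely on $S^3$. The point $p$ is the limit of the vertices, and $\nabla(\tau\varphi_p)=x/2$. Here $\bar\cN=-\log|\Gamma|$, and $d^*(p,q)^2\le8|t(p)-t(q)|$ for points $p,q$ on the line of vertices.
\end{itemize}
This is the four dimensional case of the description of Ricci shrinker spaces and their spines in \cite[Theorem 1.9, Section 7, Appendix D]{FL1}. The spine is a Euclidean factor in one time slice unless $Z$ is a static or quasi-static Ricci flat cone, and time slices are smooth outside codimension four. Compare \cite[Section 6.1]{FL2}.

\section{Estimates in cylindrical regions}\label{cyl}

By \emph{the cylinder} we mean the solution $S^2(\sqrt{2|t|})\times\R^2$, $t<0$, which has $\Sc=1/|t|$. Let $\cC$ be the cone of curvature tensors $K\,\omega\otimes\omega$, where $K>0$ and $\omega$ is a unit simple two form. Where $\Sc>0$, put
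\[
\rho=\Sc^{-1/2},\qquad |G|=\operatorname{dist}(\Rm,\cC),\qquad\beta=\rho^3|\nabla\Rm| .
\]
Define the \emph{excess} at $(x,t)$ by
\[
\ep(x,t)=\max\Big\{\rho^2|G|(x,t),\ \sup_{x'\in M}\min\big(\rho^3|\nabla\Rm|(x',t)\,h^{1-N},\ \delta_1h^{-N}\big)\Big\},
\]
where $\rho=\rho(x,t)$ and $h=1+d_t(x,x')/\rho$. The constants $N,\la,\delta_1,\delta$ will be fixed in this order, with $\delta<\delta_1$. The excess is continuous and scale invariant. It tends to zero along any sequence of pointed time slices converging smoothly to a quotient of $S^2\times\R^2$.

Put $J=\Sc\,d\mu_t/d\mu_0$ and $D=\ep\Sc+|\Delta\Sc|/\Sc$. We have $\partial_t\Sc=\Delta\Sc+2|\Rc|^2$, and $2|\Rc|^2=\Sc^2$ on $\cC$. So wherever $\ep\le1$,
\begin{equation}\label{ode}
|\partial_tJ|\le CDJ,\qquad|\partial_t\rho^2+1|\le CD\rho^2 .
\end{equation}
Fix $\Sc_*\ge1$ so large that $\Sc\ge\Sc_*/4$ only occurs at times $t>2t_*$ and at scales where (B2) applies.

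\begin{lemma}\label{close}
Take a sequence of solutions, rescaled by factors at least $\Sc_*/2$ and shifted in time. Suppose that at time $-1$, on balls about the base points whose radii tend to infinity, both $|\nabla\Rm|$ and the distance from $\Rm$ to $\cC\cap\{\Sc=1\}$ tend to zero uniformly. Then a subsequence converges smoothly on $[-1,0)$ to a quotient of the cylinder.
\end{lemma}

\begin{proof}
By (B2) and Hamilton's compactness theorem there is a complete limit of bounded curvature on $[-1-c,-1+c]$. Its slice at time $-1$ is locally symmetric, and hence a quotient of $S^2(\sqrt2)\times\R^2$. By uniqueness \cite{CZ}, the limit is a quotient of the cylinder for $t\ge-1$. Repeating the argument, we reach every negative time.
\end{proof}

In particular, if $\delta$ is small, then
\begin{equation}\label{speed}
-2\le\partial_t\rho^2\le-\tfrac12\qquad\text{wherever }\Sc\ge\Sc_*/2\text{ and }\ep\le\delta .
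\end{equation}

\begin{lemma}\label{step}
There are constants $N,c,C,C_2$ such that the following holds for every $\la\in(0,\frac1{10})$, provided $\delta_1$ and then $\delta$ are small enough. Let $\Sc(x_0,t_0)\ge\Sc_*/2$, and normalise so that $t_0=-1$ and $\Sc(x_0,t_0)=1$. Let $\ep(x_0,-1)\le\be\le\delta$ with $\be>0$, and put $U=B_{-1}(x_0,5)$.

{\rm(a)} For $x\in U$ and $t\in[-1,-\la^5]$,
\[
\ep(x,t)+|\rho^2(x,t)+t|+\int_{-1}^tD(x,s)\,ds\le C_\la\be .
\]
If $t\le-\frac12$, then $\ep(x,t)\le C_2\be$.

{\rm(b)} Let $t_j(x)$ be the time at which $\rho(x,\cdot)=\la^j$, $j=1,2$. There are maps $y:U\to B_6\subset\R^2$ and $w:B_{10}\to\R^6$ with $\|w\|_{C^2}\le C$ such that, with $w$ and $\nabla w$ evaluated at $y(x)$,
\begin{align}
\ep(x,t_1(x))&\le C\be\big(\la^{-1}|w|+|\nabla w|+\la\big),\label{up}\\
\beta(x,t_2(x))&\ge\be\big(c\la^{-2}|w|-C\big).\label{low}
\end{align}
If $|y(x)-y(x')|\le\la/10$, then $x\in B_{t_1(x')}(x',5\la)$.
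\end{lemma}

\begin{proof}
Define $L$ by $\be L^N=\delta_1$, so that $L$ is large when $\delta$ is small. At time $-1$ we have $|\nabla\Rm|\le\be(1+d_{-1}(x_0,\cdot))^{N-1}$ on $B_{-1}(x_0,L-1)$. Integrating along geodesics, we see that $\Rm$ is there within $C\delta_1$ of $\cC\cap\{\Sc=1\}$.

By Lemma \ref{close}, near each point of $B_{-1}(x_0,3L/4)$ the solution is as close as we wish to a quotient of the cylinder on $[-1,-\la^5]$. On this set we therefore have $|\Rm|\le C/|t|$, $|\nabla\Rm|\le C_\la$ and
\[
\square|\nabla\Rm|\le C_1|t|^{-1}|\nabla\Rm|
\]
with a universal $C_1\ge2$. Fix $N\ge2C_1$.

By \cite[Lemma 8.3]{Pe}, on the same set $d_t(x_0,\cdot)\ge d_{-1}(x_0,\cdot)-C$, and $\square d_t(x_0,\cdot)\ge-C|t|^{-1/2}$ in the barrier sense where $d_t(x_0,\cdot)\ge1$. Let $H=\phi(d_t(x_0,\cdot))$, where $\phi$ is smooth, $0\le\phi'\le1$, $\phi=2$ on $[0,1]$ and $\phi(s)=s$ for $s\ge3$. Then $|\nabla H|\le1$ and $\square H\ge-C|t|^{-1/2}$. For large $C$, the function
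\[
|t|^{-C_1}e^{C(1-\sqrt{|t|})}\big(C\be H^{N-1}+C_\la e^{H-L/2}\big)
\]
is a supersolution on $\{H\le L/2\}$, and it dominates $|\nabla\Rm|$ on the parabolic boundary. Also $C_\la e^{-L/4}\le\be$ if $\delta$ is small. Hence
\begin{equation}\label{crude}
|\nabla\Rm|\le C\be\,|t|^{-C_1}\big(1+d_t(x_0,\cdot)\big)^{N-1}\qquad\text{on }B_t(x_0,L/5).
\end{equation}

Interior estimates for $\square\nabla\Rm=\Rm*\nabla\Rm$ now give $|\nabla^2\Rm|\le C_\la\be(t+1)^{-1/2}$ on $U$. For $x\in U$ compare $\nabla_t\Rm=Q(\Rm)+\Delta\Rm$ with the ODE $\nabla_t\Rm=Q(\Rm)$, which preserves $\cC$. By Gronwall's lemma, $\Rm(x,t)$ stays within $C_\la\be$ of $\cC\cap\{\Sc=1/|t|\}$. For $t\le-\frac12$ these constants do not depend on $\la$.

Points $x'\notin B_t(x_0,L/5)$ contribute at most $\delta_1h^{-N}\le C\be\rho^N$ to $\ep(x,t)$. Together with \eqref{crude}, this proves (a).

It suffices to verify (b) along a subsequence of an arbitrary sequence of examples with $\be\to0$. These converge to a quotient of the cylinder. We pull them back to $S^2\times\R^2$ and let $y(x)$ be the $\R^2$ component of a nearest lift of $x$ to $S^2\times\{0\}$, the fibre of $x_0$. The last assertion of (b) holds because $\pi\sqrt2+\frac1{10}<5$.

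In Appendix \ref{lin} we construct $w$ such that, on $S^2\times B_{10}$ and for $t\in[-\frac12,-\la^5]$,
\begin{equation}\label{linest}
\begin{gathered}
c\,t^{-2}|w|-C|t|^{-1}\le\be^{-1}|\nabla\Rm|\le Ct^{-2}|w|+C|t|^{-1},\\
\be^{-1}|G|\le C|t|^{-1}|\nabla w|+C|t|^{-1/2}
\end{gathered}
\end{equation}
for all late members of the subsequence. Since $t_j(x)\to-\la^{2j}$, this gives \eqref{low} and bounds the first term of $\ep(x,t_1(x))$.

For the second term, let $t=t_1(x)$ and consider three cases.
\begin{itemize}
\item If $d_t(x,x')\le1$, then \eqref{linest} and Taylor's theorem give
\[
\la^3|\nabla\Rm|(x',t)\le C\be(\la^{-1}|w|+|\nabla w|+\la)h^2 .
\]
\item If $d_t(x,x')\ge1$ and $x'\in B_t(x_0,L/5)$, then \eqref{crude} gives
\[
\la^3|\nabla\Rm|(x',t)\,h^{1-N}\le C\be\la^{N+2-2C_1}\le C\be\la .
\]
\item The remaining points contribute at most $C\be\la^N$.
\end{itemize}
This proves \eqref{up}.
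\end{proof}

Let $z_0=(x_0,t_0)$ satisfy $\Sc(z_0)\ge\Sc_*$ and $\ep(z_0)\le\delta$, and put $r=\rho(z_0)$. The \emph{tube} of $z_0$ is
\[
\cT=\big\{(x,t):\ x\in B_{t_0}(x_0,5r),\ t\ge t_0,\ \ep(x,\cdot)\le\delta\text{ on }[t_0,t]\big\}.
\]
Let $J^*(x)$ be the supremum of $J(x,t)$ over $(x,t)\in\cT$, or zero if there is no such $t$.

\begin{theo}\label{tube}
For a suitable choice of $\la,\delta_1,\delta$ there is $\gamma>0$ such that every tube satisfies
\begin{equation}\label{mass}
\int_MJ^*d\mu_0+\iint_\cT D\,\Sc\,d\mu_t\,dt\le Cr^2
\end{equation}
and, for all $\Lambda\ge1$,
\begin{equation}\label{sard}
\big|\{t:\ \Sc(x,t)\ge\Lambda r^{-2}\text{ for some }(x,t)\in\cT\}\big|\le C\Lambda^{-\gamma}r^2 .
\end{equation}
\end{theo}

\begin{proof}
Scale so that $r=1$. For $k\ge1$ let $t_k(x)$ be the time, if there is one, at which $(x,t)\in\cT$ and $\rho=\la^k$. Let $\ep_k(x)$ and $\beta_k(x)$ be the values of $\ep$ and $\beta$ there. Then $\beta_k\le\ep_k\le\delta$. Each assertion below is made whenever the quantities in it are defined. In Steps 1 and 2 the constants are independent of $\la$, and we take $\la$ small compared with them.

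\emph{Step 1: growth persists.} In the situation of Lemma \ref{step}, suppose that $|w(y(x))|\ge\la^{5/4}$. Then \eqref{up} and \eqref{low} give $\ep(x,t_1)\le C\be\la^{-5/4}|w|$ and $\beta(x,t_2)\ge c\be\la^{-2}|w|$. Thus
\begin{equation}\label{grow}
\beta(x,t_2)\ge\max\{\be,\ \la^{-1/2}\ep(x,t_1)\}.
\end{equation}
Now suppose that $\beta_{k+1}(x)>0$ and $\beta_{k+1}(x)\ge\la^{-1/2}\ep_k(x)$. Apply Lemma \ref{step} at $(x,t_k(x))$ with $\be=\la^{1/2}\beta_{k+1}(x)$. By \eqref{up} we have $\la^{-1/2}\le C(\la^{-1}|w|+1)$, so $|w|\ge\la^{5/4}$. Then \eqref{grow} shows that the two hypotheses also hold with $k+1$ in place of $k$.

Note also that in all cases \eqref{up} gives
\begin{equation}\label{slow}
\la^2\ep_{k+1}\le C\la\ep_k\le\tfrac12\ep_k .
\end{equation}

\emph{Step 2: a tree.} A node $q$ of generation $k$ consists of a point $(x_q,t_q)$ with $\rho=\la^k$ and a positive number $\ep_q$ with $\ep(x_q,t_q)\le\ep_q\le\delta$. Put $U_q=B_{t_q}(x_q,5\la^k)$. The root is $z_0$, with $\ep_q=\delta$.

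Apply Lemma \ref{step} at $q$ with $\be=\ep_q$. A point $x\in U_q$ for which $t_{k+1}(x)$ is defined \emph{leaves} at $q$ if $|w(y(x))|\ge\la^{5/4}$, and \emph{stays} otherwise. Choose a maximal family of staying points $x_i$ such that the $y_i=y(x_i)$ are $\la/10$-separated. The children of $q$ are the points $(x_i,t_{k+1}(x_i))$, with the numbers
\[
\ep_{q_i}=\min\big\{\delta,\ C\ep_q(\la^{1/4}+|\nabla w(y_i)|)\big\}\ge\la\ep_q .
\]
They are nodes by \eqref{up}, and the sets $U_{q_i}$ cover the staying points.

Let $\chi$ be a cutoff function on $B_{10}$ which equals one on $B_7$. Let $w_a$ be a component of $w$, and let $\tilde w_a$ be its truncation at the levels $\pm s$. As in \cite{DS}, integration by parts gives
\[
\int_{B_7\cap\{|w|<s\}}|\nabla w_a|^2\le\int\chi\nabla\tilde w_a\cdot\nabla w_a\le Cs .
\]
The discs of radius $\la/20$ about the $y_i$ are disjoint. On each of them $|w|<C\la$, and $\nabla w$ varies by at most $C\la$. By the Cauchy--Schwarz inequality, $\sum_i\la^2|\nabla w(y_i)|\le C\la^{1/2}$. It follows that $\sum_i\la^2\ep_{q_i}\le C\la^{1/4}\ep_q\le\ep_q/2$.

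We now fix $\la,\delta_1,\delta$. In generation $k$ we have
\begin{equation}\label{tree}
\sum_q\la^{2k}\ep_q\le2^{-k}\delta,\qquad\ep_q\ge\la^k\delta .
\end{equation}

Assign to each $x\in B_{t_0}(x_0,5)$ a chain of nodes $q$ with $x\in U_q$, starting at the root and passing to the first available child as long as $x$ stays. If $x$ leaves in generation $m$, then Step 1 gives
\begin{equation}\label{exit}
\ep_{m+2}(x)\ge\la^m\delta,\qquad\ep_{k+1}(x)\ge\la^{-1/2}\ep_k(x)\quad(k\ge m+1).
\end{equation}

\emph{Step 3: proof of \eqref{mass}.} Let $s(x)=t_{m+1}(x)$ if $x$ leaves in generation $m$. Otherwise let $s(x)$ be the time at which the tube ends at $x$. The interval from $t_0$ to $s(x)$ is covered by the intervals on which Lemma \ref{step}(a) applies to the nodes of the chain of $x$.

By that lemma and \eqref{ode}, a node of generation $k$ contributes at most
\[
C\ep_q\int_{U_q}\Sc\,d\mu_{t_q}\le C\ep_q\la^{2k}
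\]
to $\iint DJ\,dt\,d\mu_0$. By \eqref{tree} and \eqref{ode}, the estimate \eqref{mass} therefore holds for the part $\{t\le s(x)\}$ of the tube.

If $x$ leaves in generation $m$, then Lemma \ref{step}(a) and \eqref{exit} show that the integral of $D(x,\cdot)$ over the rest of the tube is at most $C\sum_{k>m}\ep_k(x)\le C\delta$. On that part $J(x,t)\le CJ(x,s(x))$, and \eqref{mass} follows.

\emph{Step 4: proof of \eqref{sard}.} Suppose that $(x,t)\in\cT$ and $\rho(x,t)\le\la^{3j+2}$, where $j\ge1$. If $x$ leaves in generation $m\le3j$, then \eqref{exit} gives
\[
\delta\ge\ep_{3j+2}(x)\ge\la^{m-(3j-m)/2}\delta,
\]
so that $m\ge j$. In every case, then, the chain of $x$ contains a node $q$ of generation $j$. By Lemma \ref{step} and \eqref{slow},
\[
\big|t+\rho^2(x,t)-t_q-\la^{2j}\big|\le C\la^{2j}\ep_q+C\sum_{k>j}\la^{2k}\ep_k(x)\le C\la^{2j}\ep_q .
\]
Also $\rho^2(x,t)\le\la^{6j}\le C\la^{2j}\ep_q$. Thus $t$ lies in an interval of length $C\la^{2j}\ep_q$ which depends only on $q$. By \eqref{tree}, these intervals have total length at most $C2^{-j}$. This proves \eqref{sard} for large $\Lambda$. For bounded $\Lambda$ it follows from \eqref{speed}.
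\end{proof}

\section{Estimates away from the cylindrical regions}\label{away}

With $C_2\ge1$ from Lemma \ref{step}, put
\[
\Omega=\{\Sc>\Sc_*,\ \ep<\delta/C_2^2\},\qquad\Phi(W)=\iint_{W\setminus\Omega}|\Rm|^2\,d\mu_t\,dt .
\]

\begin{theo}\label{bulk}
We have $\Phi(M\times[0,T))\le C$.
\end{theo}

\begin{proof}
We work on $M\times[0,S]$ with $S<T$; no constant will depend on $S$. We shall choose $\theta$ small and then $\kappa$ small. Constants $C$ are independent of both.

Let $\cB_n$ be the class of balls $B^*(z,r)$ with $r\le\kappa\sqrt{t_*}$ such that
\[
t(z')\ge t_*\quad\text{and}\quad\cN_{z'}(\kappa^{-2}r^2)\ge-n\kappa\qquad\text{for all }z'\in B^*(z,20r).
\]
If $B^*(z,r)\in\cB_n$, then every ball with centre in $B^*(z,10r)$ and radius at most $r/2$ is in $\cB_n$. Let $A_n$ be the supremum of $r^{-2}\Phi(B^*(z,r))$ over $\cB_n$. It is finite because $S<T$. By (B1) and (B3), $A_n\le C$ when $n\kappa\le\ep_0$.

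For $n\kappa>\ep_0$ we shall show that every ball in $\cB_n$ satisfies
\begin{equation}\label{ind}
\Phi(B^*(z,r))\le(C\theta A_n+C')r^2,
\end{equation}
where $C'$ may depend on $\theta$, $\kappa$ and $A_{n-1}$. For small $\theta$ this gives $A_n\le2C'$. By (B1), after boundedly many steps $\cB_n$ contains all balls of radius $\kappa\sqrt{t_*}$ centred at times $t\ge2t_*$. A bounded number of these cover $M\times[2t_*,S]$, and the theorem follows.

\emph{Step 1: thin balls.} Fix $B^*(z,r)\in\cB_n$, and put
\[
P(s)=\{z':\ \cN_{z'}(\kappa^2s^2)<-(n-1)\kappa\}.
\]
These sets shrink as $s$ decreases, and are empty for small $s$. If $z'\in B^*(z,10r)$, $s\le r$ and $d^*(z',P(s))\ge s$, then $B^*(z',\kappa^2s)\in\cB_{n-1}$. Hence, for the balls $B^*(a,s)$ with $a\in B^*(z,5r)$ and $s\le r$ which occur below,
\begin{equation}\label{drop}
\Phi\big(B^*(a,5s)\cap\{d^*(\cdot,P(\theta s))\ge\theta s\}\big)\le C's^2 .
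\end{equation}

Fix $C_0$ so that, for every $\theta<1$, the part of a line inside a ball of radius $11$ can be covered by $C_0/\theta$ balls of radius $\theta/2$. Call $B^*(a,s)\in\cB_n$ \emph{thin} if $P(s)\cap B^*(a,10s)$ can be covered by $C_0/\theta$ balls of radius $\theta s$. In this case \eqref{drop} gives
\begin{equation}\label{thin}
\Phi(B^*(a,5s))\le(C\theta A_n+C')s^2 .
\end{equation}
So we may assume that $B^*(z,r)$ is not thin.

The compactness arguments below all have the following form. Take a sequence of examples with $\theta$ fixed and $\kappa\to0$, and rescale a ball $B^*(a,s)$ which is not thin to unit size. Limits of points of $P(s)\cap B^*(z,20r)$ lie in the set $\cS$ of (B4), with $\bar\cN=-\lim n\kappa$. Case (i) is excluded because the balls are not thin.

Call $n$ \emph{cylindrical} if $n\kappa$ is within $\frac1{100}$ of $1-\log2$ or of $1$. Both numbers are at distance more than $\frac1{20}$ from every $\log|\Gamma|$. So the limit is of type (ii) for cylindrical $n$, and of type (iii) for all other $n$.

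\emph{Step 2: cylindrical $n$.} Call $v$ a \emph{vertex at scale $s$} if the solution, based at $v$ and rescaled by $s$, is $\zeta$-close in the sense of (B4) to a space of type (ii) based at a point $o\in\cS$. The small constant $\zeta$ is chosen below, independently of $\theta$ and $\kappa$.

A point converging to a regular point of such a space eventually lies in $\Omega$. Hence, for small $\kappa$: if $B^*(a,s)\in\cB_n$ is not thin, then every point of $B^*(a,s)\setminus\Omega$ is a vertex at all scales in $[s/2,3s]$.

For $v\in B^*(z,r)\setminus\Omega$, let $s_v$ be the least number such that $v$ is a vertex at all scales in $(s_v,3r]$. Then $0<s_v\le r/2$, and $B^*(v,s_v)$ is thin by the minimality of $s_v$. Choose disjoint balls $B^*(v_j,s_j)$ of this form such that the balls $B^*(v_j,5s_j)$ cover $B^*(z,r)\setminus\Omega$. By \eqref{thin}, it suffices to prove
\begin{equation}\label{pack}
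\sum_js_j^2\le Cr^2 .
\end{equation}

In the model space, a point $p$ at time $-s^2$ with $\R^2$ component $y$ satisfies $|y|\le d^*(p,o)\le C_3(s+|y|)$, where $C_3\ge1$. Put $C_4=3C_3$ and $C_5=C_4+2$, and let $c_1>0$ be small compared with $1/(C_4C_5)$. Define
\[
t_j=t(v_j)-(c_1s_j)^2,\qquad U_j=\{x:\ d^*((x,t_j),v_j)\le C_4c_1s_j\}.
\]
Take $\zeta$ small. For $s\in[c_1s_j,2r]$, the inequality $d^*((x,t(v_j)-s^2),v_j)\le C_4s$ implies the same inequality with $C_5s$ in place of $s$, by comparison with the model. We iterate this. For $x\in U_j$ and all $s\in[c_1s_j,2r]$, the point $p=(x,t(v_j)-s^2)$ then satisfies
\begin{equation}\label{line}
d^*(p,v_j)\le C_4C_5s,\qquad\tfrac12\le s^2\Sc(p)\le2,\qquad\ep(p)\le\delta .
\end{equation}

The sets $U_j\subset M$ are disjoint. Indeed, let $x\in U_i\cap U_j$ with $t_i\le t_j$, and put $s^2=t(v_j)-t_i$. Applying \eqref{line} for both indices at $(x,t_i)$ gives $s\le2c_1s_i$. Then $d^*(v_i,v_j)\le3C_4C_5c_1s_i<s_i$, and so $i=j$.

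By \eqref{line}, at time $t(z)-2r^2$ all the $U_j$ lie within $d^*$-distance $Cr$ of $z$. There the solution is close to the model. Again by \eqref{line}, the sets $U_j\times\{t_j\}$ are therefore contained in a bounded number of tubes of scale at most $2r$. Finally $\int_{U_j}\Sc\,d\mu_{t_j}\ge cs_j^2$, by comparison with the model. So \eqref{pack} follows from \eqref{mass}.

\emph{Step 3: the covering for the other values of $n$.} Put $r_m=\theta^mr$ and $P_m=P(r_m)\cap B^*(z,10r)$. Start with $\cA_0=\{z\}$ and $\cD_0=\emptyset$. Given the first $m$ stages, choose a maximal $r_{m+1}$-separated subset of
\[
\Big(P_{m+1}\cap\bigcup_{a\in\cA_m}B^*(a,3r_m)\Big)\setminus\bigcup_{l\le m}\bigcup_{b\in\cD_l}B^*(b,r_l).
\]
Its points form $\cD_{m+1}$ if their balls of radius $r_{m+1}$ are thin, and $\cA_{m+1}$ otherwise. The process terminates. By induction on $m$, the ball $B^*(z,r)$ is covered by the balls $B^*(b,2r_m)$, $b\in\cD_m$, and the sets
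\[
W_a=B^*(a,2r_m)\cap\{d^*(\cdot,P_{m+1})\ge r_{m+1}\},\qquad a\in\cA_m .
\]

For small $\kappa$ we claim that, if $m\ge1$, $b\in\cA_m\cup\cD_m$, $p\in P_m$ and $d^*(b,p)\ge r_m$, then
\begin{equation}\label{sep}
d^*(b,p)^2\le9|t(b)-t(p)| .
\end{equation}
Let $l<m$ be the least index with $r_{l+1}\le d^*(b,p)$. By construction, $b$ is within $4r_l$ of some $a\in\cA_l$. Thus $b$ and $p$ lie in $P(r_l)\cap B^*(a,10r_l)$, and $B^*(a,r_l)$ is not thin. So \eqref{sep} follows from (B4)(iii) by compactness.

In particular, the intervals of radius $r_m^2/18$ about the times $t(b)$, for $b\in\cD_m$ and all $m$, are disjoint. Hence $\sum_m\sum_{b\in\cD_m}r_m^2\le Cr^2$. By \eqref{thin}, the balls $B^*(b,2r_m)$ contribute an admissible amount to \eqref{ind}.

Call $a\in\cA_m$, $m\ge1$, \emph{full} if every time within $20r_m^2$ of $t(a)$ is within $r_{m+2}^2$ of $t(P_{m+1})$. If $a$ is not full, choose a time violating this, and let $I_a$ be the interval of radius $r_{m+2}^2/2$ about it. If $a'\in\cA_{m'}$ is not full and $m'\ge m+3$, then $I_{a'}\cap I_a=\emptyset$, because $a'\in P_{m+1}$. Within one stage the $I_a$ have bounded overlap by \eqref{sep}. So the sum of $r_m^2$ over the points which are not full is at most $C\theta^{-4}r^2$. By \eqref{drop}, their sets $W_a$, together with $W_z$, contribute at most $C'r^2$.

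\emph{Step 4: full points.} Let $a\in\cA_m$ be full. Put
\begin{gather*}
W_a^+=B^*(a,3r_m)\cap\{d^*(\cdot,P_{m+1})\ge r_{m+1}/2\},\\
\omega_m(p)=\cW_p(r_m^2)-\cW_p(30r_m^2).
\end{gather*}
Let $p_1,p_2\in P_{m+1}$ be such that $r_m^{-2}(t(p_j)-t(a))$ lies in $[10,13]$ for $j=1$ and in $[15,18]$ for $j=2$. We claim that, for small $\kappa$ and large $C'$,
\begin{equation}\label{neck}
\Phi(W_a)\le C'r_m^2\big(\omega_m(p_1)+\omega_m(p_2)\big)+\theta\,\Phi(W_a^+).
\end{equation}

Otherwise take counterexamples with $\kappa\to0$ and $C'\to\infty$, rescaled so that $r_m=1$, and put $\sigma^2=\Phi(W_a)>0$. By \eqref{sep}, the points $p_1,p_2$ stay at bounded distance from $a$. Before time $t(p_2)$ the limit is a cone $\R^4/\Gamma$.

There are points of $W_a$ at which $|\Rm|\ge c\sigma$; let $v$ be a limit of such points. It is not a vertex of the cone, since by fullness and \eqref{sep} it would then be within $C\theta^2<\theta$ of the limit of $P_{m+1}$. So the convergence is smooth on a neighbourhood $O$ of $v$. We may take $O\subset W_a^+$.

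Eventually $O$ does not meet $\Omega$. Indeed, a point of $O\cap\Omega$ would have $\rho\to\infty$. By the definition of $\ep$ and (B2), the time slices about it would converge to flat $\R^4$. But these slices contain loops of bounded length whose holonomy tends to a nontrivial element of $\Gamma$.

Thus $\|\Rm/\sigma\|^2_{L^2(O)}\le1/\theta$. By interior estimates, $\Rm/\sigma$ subconverges smoothly near $v$ to a tensor $X$ with $X(v)\ne0$, which satisfies both Bianchi identities.

Let $\tau_j=t(p_j)-t$ and $F^j=\tau_j(\Rc+\nabla^2\varphi_{p_j})-g/2$. Since \eqref{neck} fails, \eqref{W} shows that $F^j/\sigma\to0$ in $L^2$ near $v$. Divide the identity
\[
\nabla_aF^j_{bc}-\nabla_bF^j_{ac}=\tau_j(\nabla_a\Rc_{bc}-\nabla_b\Rc_{ac})+\Rm_{abcd}\nabla_d(\tau_j\varphi_{p_j})
\]
by $\sigma$ and pass to the limit. Writing $X_{bc}$ for the Ricci contraction of $X$, we get
\[
\tau_j(\partial_aX_{bc}-\partial_bX_{ac})+\tfrac12X_{abcd}x_d=0,\qquad j=1,2 .
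\]
As $\tau_1\ne\tau_2$, both terms vanish. The contracted Bianchi identity gives $\partial_aX_{abcd}=0$, and so $0=\partial_a(X_{abcd}x_d)=-X_{bc}$. Thus $X$ is a Ricci flat algebraic curvature tensor on the three dimensional space $x^\perp$. Hence $X=0$. This contradiction proves \eqref{neck}.

It remains to choose the points $p_j$ and to sum. For a time $t$, take the largest $l$ such that some $p\in P_l$ has $|t(p)-t|<r_l^2$, if there is one. Let $p(t)$ be such a point, chosen measurably with countably many values. If $a\in\cA_m$ is full and $|t-t(a)|\le20r_m^2$, then $l\ge m+1$.

Choose $p_1$ and $p_2$ among the points $p(t)$ with $t$ in $t(a)+[11,12]r_m^2$ and $t(a)+[16,17]r_m^2$ respectively, so that $\omega_m(p_j)$ is at most its average over the interval. Within one stage these intervals have bounded overlap by \eqref{sep}. By (B1),
\[
\sum_{a\text{ full}}r_m^2\big(\omega_m(p_1)+\omega_m(p_2)\big)\le C\int\sum_m\omega_m(p(t))\,dt\le Cr^2 .
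\]

The sets $W_a^+$ lie in $B^*(z,5r)$. They have bounded overlap within one stage, and are disjoint when the stages differ by at least two. So $\sum\Phi(W_a^+)\le CA_nr^2$. Summing \eqref{neck} completes the proof of \eqref{ind}.
\end{proof}

\section{Integral inequalities in four dimensions}\label{ineq}

\begin{lemma}\label{roots}
The set $\Omega$ is covered by countably many tubes $\cT_i$ whose scales $r_i$ satisfy $\sum_ir_i^2\le C$.
\end{lemma}

\begin{proof}
Call a point an \emph{entry point} if $\Sc\ge\Sc_*$ and $\ep\le\delta/C_2$, with equality in at least one of the two. Following a point of $\Omega$ backwards in time with $x$ fixed, we reach an entry point before either inequality fails.

Choose entry points $z_i=(x_i,t_i)$ successively, and put $r_i=\rho(z_i)$. We take $z_i$ to be an earliest one outside the boxes
\[
B_{t_j}(x_j,r_j)\times[t_j,t_j+r_j^2/2),\qquad j<i .
\]

For small $c$, consider the cells $B_{t_i}(x_i,cr_i)\times[t_i-c^2r_i^2,t_i]$. By (B2) and Shi's estimates, $r_i^2\Sc\in[\frac34,\frac54]$ on the $i$th cell, and the metrics there are uniformly equivalent. If two cells met, the later point would lie in the box of the earlier one. So the cells are disjoint.

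In particular only finitely many $z_i$ occur before any time $S<T$, and the boxes cover all entry points. Lemma \ref{step}(a) gives $\ep\le\delta$ on each box. So the tubes of the $z_i$ cover $\Omega$.

If $\ep(z_i)=\delta/C_2$, then the $i$th cell does not meet $\Omega$. Otherwise Lemma \ref{step}(a), applied at a point of the intersection, would give $\ep(z_i)<\delta/C_2$. Such a cell therefore has $\Phi\ge cr_i^2$. If instead $\Sc(z_i)=\Sc_*$, then the cell has volume at least $c$. The lemma follows from Theorem \ref{bulk} and the bound on the total volume.
\end{proof}

Let $J_i^*$ be the function $J^*$ of the tube $\cT_i$. By \eqref{mass} and Lemma \ref{roots},
\begin{equation}\label{total}
\sum_i\Big(\int_MJ_i^*\,d\mu_0+\iint_{\cT_i}D\,\Sc\,d\mu_t\,dt\Big)\le C .
\end{equation}

\begin{theo}\label{final}
Let $(M^4,g(t))_{t\in[0,T)}$ be as in Theorem \ref{main}. Then
\begin{equation}\label{f1}
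\sup_t\int_Mf\,d\mu_t+\iint_{(M\times[0,T))\setminus\Omega}\big(|\Rm|^2+f^2\big)\,d\mu_t\,dt\le C .
\end{equation}
For each $\Lambda\ge2$ there is a set $E_\Lambda$ with $|E_\Lambda|\le C/\Lambda$ and
\begin{equation}\label{f2}
\iint_{\Omega\cap\{t\notin E_\Lambda\}}\Sc^2\,d\mu_t\,dt\le C\log\Lambda .
\end{equation}
\end{theo}

\begin{proof}
We use Cao's evolution equation for $f$ \cite{Cao} in the integrated form of \cite[Lemma 3.1]{Si}:
\[
\frac d{dt}\int_Mf\,d\mu_t\le\int_M\Big(-2f^2+\frac{4\Rm(\Rc,\Rc)}{\Sc+2}-f\Sc\Big)d\mu_t .
\]
The integrand is always at most $-f^2+C|\Rm|^2$, and we use this outside $\Omega$. For a tensor in $\cC$ we have $|\Rc|^2=\Sc^2/2$ and $\Rm(\Rc,\Rc)=\Sc^3/4$, so the integrand equals $\Sc^3/(\Sc+2)^2$. On $\Omega$ it is therefore at most $\Sc+C|G|\Sc\le\Sc+CD\Sc$.

The evolution of the volume gives $\iint(\Sc+1)\,d\mu_t\,dt\le C$. So \eqref{f1} follows from Theorem \ref{bulk} and \eqref{total}.

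Let $E_\Lambda$ be the set of times $t$ such that $\Sc(x,t)\ge\Lambda^{1/\gamma}r_i^{-2}$ for some $i$ and some $(x,t)\in\cT_i$. By \eqref{sard} and Lemma \ref{roots}, $|E_\Lambda|\le C/\Lambda$. For fixed $x$ and $i$, \eqref{speed} gives
\begin{equation}\label{age}
\int_{\{t\notin E_\Lambda:\ (x,t)\in\cT_i\}}\Sc J\,dt\le CJ_i^*(x)\log\Lambda .
\end{equation}
Integrating over $M$ and using \eqref{total}, we obtain \eqref{f2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{cor}]
The estimate \eqref{m1} is contained in \eqref{f1}. On $\Omega$ we have $|\Rm|^2+f^2\le C\Sc^2$. Hence $\int_{[0,T)\setminus E_\Lambda}\cE\,dt\le C\log\Lambda$, which gives \eqref{m2} and \eqref{m3}.

By \eqref{m2}, $|\{\cE>\Lambda\}|\le C\Lambda^{-1}\log\Lambda$. This gives (a), and $S^2\times T^2$ shows that $q=1$ fails. It also gives (b), with $E=\{t:\cE(t)>2+(T-t)^{-k-1}\}$. Finally, Theorem \ref{final} and H\"older's inequality give
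\[
\int_0^S\cE\,dt\le C\log\Lambda+C\Lambda^{-(1-1/p)}\Big\|\int_M\Sc^2d\mu_t\Big\|_{L^p(0,S)} .
\]
Choosing $\Lambda\ge2$ so that the last term is bounded proves (c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{coeff}]
Let $\Sigma'$ be the set of $x$ such that $\Sc(x,t)\to\infty$ and $(x,t)$ lies in one tube $\cT_i$ for all $t$ near $T$. A point of $\Sigma$ eventually stays in $\Omega$, so $\Sigma\subset\Sigma'$. By \eqref{ode} and \eqref{total}, for almost every $x\in\Sigma'$ the integral $\int^TDJ\,dt$ is finite and the limit $J_T(x)$ exists.

If $J_T(x)>0$, then $\int^TD\,dt<\infty$. By \eqref{ode} this gives $(T-t)\Sc\to1$. Lemma \ref{step}(a) gives $\ep(x,t)\le C\int_{t-\rho^2/4}^tD\,ds\to0$. So $x\in\Sigma$ by Lemma \ref{close}. Thus $J_T=0$ almost everywhere on $\Sigma'\setminus\Sigma$.

Now $|\Rm|^2=\Sc^2$ on $\cC$, and $\Sc$ is comparable to $1/(T-t)$ on $\Sigma'$ by \eqref{speed}. Hence
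\begin{equation}\label{ptw}
(T-t)|\Rm|^2\frac{d\mu_t}{d\mu_0}\longrightarrow J_T\qquad\text{almost everywhere on }\Sigma' .
\end{equation}
By Fatou's lemma, $\liminf_{t\nearrow T}(T-t)\int_M|\Rm|^2d\mu_t\ge\int_\Sigma J_T\,d\mu_0$. This gives the lower bound.

For the upper bound, discard the times in $E_\Lambda\cup(T-1/\Lambda,T)$ and the complement of $\Omega$. This costs only a constant, by Theorem \ref{final}. What is left, divided by $\log\Lambda$, is $\int_M\psi_\Lambda\,d\mu_0$, where
\[
\psi_\Lambda(x)=\frac1{\log\Lambda}\int_{\{t\le T-1/\Lambda:\ t\notin E_\Lambda,\ (x,t)\in\Omega\}}|\Rm|^2\frac{d\mu_t}{d\mu_0}\,dt .
\]
By \eqref{age}, $\psi_\Lambda\le C\sum_iJ_i^*$, which is integrable. Almost everywhere on $\Sigma'$ we have $\limsup\psi_\Lambda\le J_T$, by \eqref{ptw}.

If $x\notin\Sigma'$, then $\Sc(x,\cdot)$ is bounded on each single tube. The contribution of $\cT_i$ to $\psi_\Lambda(x)$ therefore tends to zero, and it is at most $CJ_i^*(x)$. So $\psi_\Lambda\to0$ almost everywhere outside $\Sigma'$. The reverse Fatou lemma completes the proof.
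\end{proof}

\appendix
\section{Notes on the linearisation at the cylinder}\label{lin}

Here we prove \eqref{linest}. We have a sequence of solutions with $\be\to0$, pulled back to $S^2\times\R^2$ and converging smoothly to the cylinder. We may assume that they exist beyond time $-\frac12$.

Nearest point projection to $\cC$ gives a decomposition $\Rm=K\,\omega\otimes\omega+G$. Let $\Pi$ be the orthogonal projection onto the plane $V$ of $\omega$. We use orthonormal frames in which $i,j,l\in\{1,2\}$ refer to $V$ and $p,q\in\{3,4\}$ refer to $V^\perp$. Since $G$ is normal to $\cC$, we have $G_{1212}=G_{12ip}=0$.

By \eqref{crude}, the Gronwall estimate following it, and interior estimates, the limits
\[
\dot K=\lim\be^{-1}\Big(K-\frac1{2|t|}\Big),\qquad\Theta_{a,ip}=\lim\be^{-1}\nabla_a\Pi_{ip},\qquad\dot G=\lim\be^{-1}G
\]
exist smoothly along a subsequence for $t>-1$. They grow at most polynomially in $y\in\R^2$. At time $-\frac12$ the bounds, including those for derivatives, are independent of $\la$ and $\delta_1$.

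\emph{The equations.} We have $\square\Rm=Q(\Rm)$, where
\[
Q_{abcd}=\Rm_{abef}\Rm_{cdef}+2\Rm_{aecf}\Rm_{bedf}-2\Rm_{aedf}\Rm_{becf}.
\]
The components $Q_{1212}$, $Q_{12ip}$ and $Q_{3434}$ contain no terms linear in $G$. Hence $\square K-2K^2$, $\square\Pi$ and $\square G_{3434}$ are $O(\be^2)$, together with their derivatives.

Along the Ricci flow, $\square\nabla_a\xi_c=\nabla_a\square\xi_c+2\Rm_{abcd}\nabla_b\xi_d$ for a one form $\xi$. For other tensors there is one such curvature term for each index. In the limit we obtain
\begin{gather*}
\square(t^2\dot K)=0,\qquad\square\dot G_{3434}=0,\qquad\square\Theta_{q,ip}=0,\\
\square\Theta_{l,ip}=|t|^{-1}\big(\delta_{li}\Theta_{j,jp}-\Theta_{i,lp}\big).
\end{gather*}
The Ricci identity for $\Pi$ gives
\begin{equation}\label{ricid}
\dot G_{abpi}=\nabla_a\Theta_{b,ip}-\nabla_b\Theta_{a,ip}.
\end{equation}
With the first Bianchi identity, this determines every component of $\dot G$ except $\dot G_{3434}$.

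\emph{The function $\dot K$ has no first spherical harmonics.} We work at time $-\frac12$, near a fibre $S^2\times\{y_0\}$. Write $V=\ker(dy-\alpha)$, where $\alpha$ is an $\R^2$-valued one form on $S^2$, depending on $y$ and tending smoothly to zero.

By the implicit function theorem there are maps $u:S^2\to\R^2$, converging smoothly to $y_0$, such that $\xi=du-\alpha(\cdot,u)$ is coclosed on the round sphere. The form $\xi$ is the pullback of $dy-\alpha$ to the graph $\Sigma_u$ of $u$. The restriction of $d(dy-\alpha)$ to $V$ is $O(|\nabla\Pi|)=O(\be)$, and its other components are $o(1)$. So
\[
\|d\xi\|_{C^{1/2}}\le C\be+o(1)\|\xi\|_{C^{1/2}}.
\]
Since $S^2$ carries no harmonic one forms, $\|\xi\|_{C^{1,1/2}}\le C\be$.

Thus the angle between $T\Sigma_u$ and $V$, and the second fundamental form of $\Sigma_u$, are $O(\be)$. By the Gauss equation, $\Sigma_u$ has curvature $K_u=K+O(\be^2)$.

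The Kazdan--Warner identity \cite{BE} states that $\int_{\Sigma_u}(K_u-1)\operatorname{div}Y=0$ for every conformal vector field $Y$ on $\Sigma_u$. The induced metrics converge to the round one. By uniformisation, we may let $Y$ converge to the gradient of any first spherical harmonic. Dividing by $\be$ proves the claim at time $-\frac12$, and the equation for $\dot K$ preserves it.

\emph{The estimates.} Consider a solution of the heat equation on the cylinder with polynomial growth, whose expansion in spherical harmonics begins in degree $k$. By separation of variables it is $O(|t|^{k(k+1)/2})$ for bounded $y$. Therefore
\[
t^2\dot K=\bar K(y,t)+O(|t|^3),
\]
where $\bar K$ solves the heat equation on $\R^2$.

Let $\Theta^+$ be the sum of the pure trace and antisymmetric parts of $\Theta_{l,ip}$ in the indices $l,i$. It consists of four scalar functions, and $\square(|t|\Theta^+)=0$. So $|t|\Theta^+=\bar\Theta(y,t)+O(|t|)$, where $\bar\Theta$ solves the heat equation on $\R^2$. The remaining parts of $\Theta$ satisfy $\square\Theta=0$ or $\square\Theta=-|t|^{-1}\Theta$. They are bounded for bounded $y$ by the maximum principle, and so is $\dot G_{3434}$. By interior estimates, each derivative of any of these error terms costs at most a factor $C|t|^{-1/2}$.

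The functions $\bar K$ and $\bar\Theta$ extend to $t=0$ with bounded derivatives. Put
\[
w(y)=\big(\nabla\bar K,\bar\Theta\big)(y,0)\in\R^6 .
\]
Then $\|w\|_{C^2(B_{10})}\le C$. Replacing time $t$ by time $0$ in $\bar K$, $\bar\Theta$ or their derivatives causes an error $O(|t|)$. From \eqref{ricid} we get
\[
|\dot G|\le C|t|^{-1}|\nabla w|+C|t|^{-1/2},\qquad|\nabla\dot G|\le C|t|^{-1}.
\]
Finally,
\[
\lim\be^{-1}\nabla\Rm=\nabla\dot K\,\omega\otimes\omega+\frac1{2|t|}\,\ell(\Theta)+\nabla\dot G,
\]
where $\ell$ is a fixed injective linear map with values orthogonal to $\omega\otimes\omega$. The norm of the sum of the first two terms is comparable to $t^{-2}|w|$, up to an error $O(|t|^{-1})$. This gives \eqref{linest} in the limit. After enlarging $C$ by one, it also holds for all late members of the subsequence.

\end{document}
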